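\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{exs}{Examples}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Gam}{\Gamma}
\newcommand{\lfo}{\lambda_{FO}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title[Integrality of the Furuta--Ohta invariant]{Hilbert reciprocity and the integrality of the Furuta--Ohta invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth $4$-manifold with the $\Z[\Z]$-homology of $S^1\times S^3$. The Furuta--Ohta invariant $\lfo(X)$ is one quarter of a signed count of irreducible flat $\SU(2)$ connections on $X$, and is conjectured to be an integer lift of the Rohlin invariant. We prove that it is always an integer, with no assumption on the cross-sections of $X$ or on the singularities of the moduli space. The reason is arithmetic. The quaternion algebras carried by the character variety of $\pi_1(X)$ are unramified at all finite places, so they ramify at an even number of real places, and these places are the unitary representations. We also give a criterion for integrality when the Alexander module is non-zero.
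\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $X$ be a closed oriented smooth $4$-manifold with the integral homology of $S^1\times S^3$, and set $\Gam=\pi_1(X)$. One calls $X$ a \emph{$\Z[\Z]$-homology $S^1\times S^3$} if, in addition, its infinite cyclic cover has the homology of $S^3$. For such manifolds Furuta and Ohta \cite{FO} introduced an analogue of Casson's invariant. In the normalization of Ruberman and Saveliev \cite{RS1} it is
\[
\lfo(X)=\tfrac14\,\#\mathcal M^*(X),
\]
where $\mathcal M^*(X)$ is the moduli space of irreducible anti-self-dual connections on the trivial $\SU(2)$ bundle, counted with signs after a small perturbation. Before perturbation these connections are flat. Furuta and Ohta conjectured in 1993 that $\lfo(X)$ reduces modulo $2$ to the Rohlin invariant $\rho(X)\in\Z/2$. Part of this conjecture is that $\lfo(X)$ is an integer at all, and that is what we prove here.

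Two things are known about this question. The group $H^1(X;\Z/2)$ acts freely on $\mathcal M^*(X)$ and preserves signs, so $\lfo(X)$ is at worst a half-integer \cite[\S4]{RS2}. If a generator of $H_3(X)$ is represented by an embedded integral homology sphere, then $\lfo(X)$ is half a Lefschetz number in instanton Floer homology, and in this case it is an integer \cite[\S5]{RS2}; see also \cite{Anvari}. Integrality is sometimes quoted without this hypothesis, but we know of no earlier proof that avoids it, and no such hypersurface is known to exist in general. The full conjecture holds for mapping tori of finite order diffeomorphisms of homology spheres \cite{RS1}. Surgery formulas are given in \cite{Ma}, and a Seiberg--Witten invariant expected to agree with $\lfo$ up to sign is constructed in \cite{MRS}.

The missing factor of two comes from Galois theory. It is already visible in the simplest cases.

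\begin{exs}
Take $X=S^1\times\Sigma$ for a homology sphere $\Sigma$. The Poincar\'e sphere has two irreducible $\SU(2)$ characters. They arise from one quaternion algebra over $\Q(\sqrt5)$, which ramifies at both real places. The Brieskorn sphere $\Sigma(2,3,7)$ also has two. They arise from a quaternion algebra over $\Q(\cos\frac{2\pi}{7})$ that ramifies at two of the three real places. Neither algebra ramifies at a finite place, so in both cases Hilbert reciprocity forces the number of $\SU(2)$ characters to be even.
\end{exs}

The mechanism behind these examples is taken from work of Chinburg, Reid, and Stover \cite{CRS} on hyperbolic knots. They show that finite ramification of the canonical quaternion algebra on a character variety is detected by the Alexander polynomial, and so cannot occur when that polynomial is trivial, while real ramification detects $\SU(2)$ characters \cite[Cor.\ 1.6, Thm.\ 1.8]{CRS}. The hypothesis of Furuta and Ohta says in particular that the Alexander module of $X$ is trivial. This leads to our main result.

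\begin{thm}\label{thm:Main}
If $X$ is a $\Z[\Z]$-homology $S^1\times S^3$, then $\lfo(X)$ is an integer.
\end{thm}

To state more general results, write $\Gam'=[\Gam,\Gam]$ and $\Lambda=\Z[t,t^{-1}]$, and let $H=\Gam'/[\Gam',\Gam']$ be the Alexander module. Let $\C_\alpha$ be the $\Lambda$-module $\C$ on which $t$ acts by $\alpha$. We call $\Gam$, or $X$, \emph{admissible} if $\Hom_\Lambda(H,\C_\alpha)=0$ whenever $|\alpha|=1$. This is equivalent to the vanishing of $H^1(X;\C_\alpha)$ for all such $\alpha\ne1$, and $\lfo(X)\in\frac14\Z$ is defined for every admissible $X$ \cite{LRS1,Ma}. It need not be an integer in this generality \cite{LRS1}. We say \emph{strongly admissible} if moreover $(t+1)H=H$, which means that $\Gam$ has no non-abelian dihedral quotient. An ideal of $\Lambda$ is \emph{self-conjugate} if it is preserved by $t\mapsto t^{-1}$.

\begin{thm}\label{thm:Star}
Let $X$ be a homology $S^1\times S^3$ whose Alexander module satisfies:

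\medskip
\noindent $(\star)$ $\m H=H$ for every self-conjugate maximal ideal $\m$ of $\Lambda$.
\medskip

\noindent Then $X$ is strongly admissible and $\lfo(X)$ is an integer.
\end{thm}

Theorem \ref{thm:Main} follows from the case $H=0$. When $(\star)$ fails, the fractional part of $\lfo$ is carried by the finite places, and these see only solvable quotients of $\Gam$. Let $\Gam^{(\omega)}$ be the intersection of the derived series of $\Gam$.

\begin{thm}\label{thm:Solvable}
For a strongly admissible homology $S^1\times S^3$, the class of $\lfo(X)$ in $\Q/\Z$ depends only on the isomorphism type of the group $\Gam/\Gam^{(\omega)}$.
\end{thm}

The arithmetic part of the argument has a consequence that does not involve manifolds. Let $R(\Gam)$ be the space of conjugacy classes of homomorphisms $\Gam\to\SO(3)$ with non-abelian image.

\begin{thm}\label{thm:Euler}
Let $\Gam$ be a finitely presented group that is either perfect, or has abelianization $\Z$ and satisfies $(\star)$. Then $R(\Gam)$ has even Euler characteristic.
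\end{thm}

When all irreducible flat connections are non-degenerate, Theorem \ref{thm:Star} follows quickly from reciprocity. The difficulty lies in the degenerate case, because perturbed connections are not flat and have no trace fields. We therefore show that, modulo $2$, the perturbed count equals the number of unitary real points of a zero-cycle defined over $\Q$ on the unperturbed character variety (Theorem \ref{thm:Count}). The formula is modeled on Siebert's expression for a virtual class \cite{Siebert}. That half of the curvature can stand in for all of it is an idea familiar from counting sheaves on Calabi--Yau fourfolds \cite{BJ}. The formula could contain non-algebraic corrections from the index bundle, and in \S\ref{sec:Index} we use Adams operations to show that these vanish.

\begin{rem}
We do not prove the congruence $\lfo(X)\equiv\rho(X)$ modulo $2$. Theorem \ref{thm:Main} is the reduction of that conjecture modulo $\Z$. The examples in \S\ref{sec:Examples} show that $(\star)$ cannot be dropped from Theorem \ref{thm:Star}, and that admissibility alone does not suffice in Theorem \ref{thm:Solvable}.
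\end{rem}

\section{Representations and character varieties}\label{sec:Char}

This section sets up the character variety over $\Q$ and its quaternion algebras.

\medskip
\noindent\textbf{Assumptions:} In \S\ref{sec:Char} and \S\ref{sec:Recip}, $\Gam$ is a finitely presented group with abelianization $\Z$. Then $H$ is a finitely generated $\Lambda$-module and $(t-1)H=H$.

\subsection{}
We begin with the conditions on $H$.

\begin{lem}\label{lem:StarAdm}
If $\Gam$ satisfies $(\star)$, then it is strongly admissible.
\end{lem}

\begin{proof}
By Nakayama's lemma, $(\star)$ says that the support of $H$ contains no self-conjugate maximal ideal. Every ideal containing $t+1$ is self-conjugate, so $(t+1)H=H$.

Suppose that $H\to\C_\alpha$ is non-zero with $|\alpha|=1$, and let $\mathfrak p$ be the kernel of evaluation at $\alpha$. The image is a non-zero torsion-free $\Lambda/\mathfrak p$-module, so every maximal ideal containing $\mathfrak p$ lies in the support of $H$. It is enough to find a self-conjugate one. If $\alpha$ is transcendental or $\pm1$, take $(2,t-1)$. Otherwise $\Q(\alpha)$ is quadratic over $\Q(\alpha+\alpha^{-1})$, with Galois group generated by $\alpha\mapsto\alpha^{-1}$. Infinitely many primes are inert in this extension. Choose one at which $\alpha$ is a unit and take its preimage in $\Lambda$.
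\end{proof}

\begin{lem}\label{lem:Compact}
If $\Gam$ is strongly admissible, then $R(\Gam)$ is compact, and every representation in $R(\Gam)$ is irreducible on $\C^3$.
\end{lem}

\begin{proof}
A subgroup of $\SO(3)$ that is reducible on $\C^3$ preserves a real line, so lies in a copy of $\mathrm O(2)$. A non-abelian representation into $\mathrm O(2)$ maps $\Gam'$ non-trivially to $\SO(2)$, with $t$ acting by inversion. This contradicts $(t+1)H=H$.

The abelian representations form a copy of $\Hom(\Z,\SO(3))=\SO(3)$. At such a representation, a cocycle in $Z^1(\Gam;\mathfrak{so}_3)$ restricts on $\Gam'$ to a $\Lambda$-linear map $H\to\mathfrak{so}_3$, which vanishes by admissibility. Thus the Zariski tangent space $Z^1(\Gam;\mathfrak{so}_3)$ has dimension $3$, and $\Hom(\Gam,\SO(3))$ is locally contained in a $3$-manifold. The abelian representations are therefore open, and their complement is compact.
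\end{proof}

\subsection{}\label{ssec:U}
Fix a presentation $\Gam=\langle x_1,\dots,x_m\mid r_1,\dots,r_l\rangle$ with $m\ge2$. Let $G$ be the special orthogonal group over $\Q$ of a sum of three squares. It is the automorphism group of the rational Hamilton quaternions, and $G(\R)=\SO(3)$.

Let $(G^m)^\circ\subset G^m$ be the set of tuples that generate the algebra of $3\times3$ matrices. This set is the preimage of an open subset $U$ of the affine quotient of $G^m$ by conjugation. Its points have closed orbits and trivial stabilizers. By Luna's slice theorem \cite{Luna}, $U$ is a smooth variety over $\Q$ of dimension $n=3m-3$, and $(G^m)^\circ\to U$ is a principal $G$-bundle.

The matrices $r_j(g)-1$ depend equivariantly on $g\in(G^m)^\circ$, so together they descend to a section $f$ of a vector bundle on $U$. Let $Z\subset U$ be the zero scheme of $f$ and $I$ its ideal sheaf. Some relator has a non-zero exponent sum, so $I\ne0$. The scheme $Z$ may be singular, non-reduced, and of any dimension.

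Twisting the Hamilton quaternions by the principal bundle gives a quaternion Azumaya algebra on $U$. This is the analogue for $G$ of the canonical algebra of \cite{CRS}. Write $Q_u$ for its fiber at a point $u$ with residue field $k(u)$. The $m$ coordinates descend to automorphisms of $Q_u$, which are inner. For $u\in Z$ we obtain a homomorphism
\[
\rho_u:\Gam\to Q_u^*/k(u)^*
\]
with non-abelian image.

\medskip
\noindent\textbf{Notation:} Let $U^c\subset U(\R)$ be the open and closed set of real points at which $Q_u$ is a division algebra. These are the points over which the principal bundle is trivial, so $U^c=(G^m)^\circ(\R)/\SO(3)$. On $U^c$ we put $|f([g])|^2=\sum_j\|r_j(g)-1\|^2$. For a scheme $Y$ over $U$, let $Y^c\subset Y(\R)$ be the preimage of $U^c$. If $\Gam$ is strongly admissible, Lemma \ref{lem:Compact} gives
\[
Z^c=R(\Gam).
\]
A closed point $u\in U$ is \emph{bad} if $Q_u$ ramifies at some finite place of the number field $k(u)$.

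\section{Ramification and reciprocity}\label{sec:Recip}

We first locate the bad points of $Z$, and then show that their absence forces certain characteristic numbers to vanish.

\subsection{Finite places}
Let $k_v$ be a finite extension of $\Q_p$ with residue field $\F_q$, and let $\Delta$ be the quaternion division algebra over $k_v$. We recall its structure from \cite[\S\S2.6, 6.4]{MR}. The maximal order $\mathcal O$ has a maximal ideal $\mathfrak P=\varpi\mathcal O$, where $\varpi^2$ is a uniformizer of $k_v$. One has $\mathcal O/\mathfrak P=\F_{q^2}$, and conjugation by $\varpi$ induces $x\mapsto x^q$ on this field.

Put $P=\Delta^*/k_v^*$. Let $P_0$ be the image of $\mathcal O^*$, which has index two, and for $j\ge1$ let $P_j$ be the image of $1+\mathfrak P^j$. These are open normal subgroups with trivial intersection. Each $P_j/P_{j+1}$ is a finite abelian group on which $P_1$ acts trivially. In particular, $P$ is compact and prosolvable.

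The next proof is the filtration argument of \cite[Thm.\ 5.9]{CRS}, adapted from the norm one group to $P$.

\begin{prop}\label{prop:NoBad}
If $\Gam$ satisfies $(\star)$, then $Z$ has no bad points.
\end{prop}

\begin{proof}
A bad point gives a homomorphism $\rho:\Gam\to P$ with non-abelian image. Let $j\ge0$ be the largest integer with $\rho(\Gam')\subset P_j$. Then $\rho$ induces a non-zero $\Lambda$-linear map $H\to P_j/P_{j+1}$, where $t$ acts on the target through conjugation by the image $g$ of a lift of $t$ to $\Gam$. Hence $\m H\neq H$ for some maximal ideal $\m$ containing the annihilator of $P_j/P_{j+1}$. We show that $\m$ is self-conjugate.

Suppose that $g\notin P_0$, so $g$ is represented by $a\varpi$ with $a\in\mathcal O^*$. Then $g^2$ is represented by a unit with residue $\bar a^{1+q}\in\F_q^*$, so $g^2\in P_1$. Thus $t^2-1\in\m$, and $\m$ is self-conjugate.

Now suppose that $g$ is represented by $a\in\mathcal O^*$. If $j=0$, then $t$ acts trivially and we conclude as before. If $j\ge1$, then $P_j/P_{j+1}$ is a quotient of $\mathfrak P^j/\mathfrak P^{j+1}\cong\F_{q^2}$, on which $t$ acts as multiplication by $\zeta=\bar a^{1-q^j}$. So $\m$ is the kernel of evaluation at $\zeta$. Since $\zeta^{-1}=\zeta^q$ is a Galois conjugate of $\zeta$, this ideal is self-conjugate. Every case contradicts $(\star)$.
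\end{proof}

\begin{prop}\label{prop:NearBad}
Let $\Gam_1$ and $\Gam_2$ be presented as quotients of one free group $F$ of rank $m$, with ideal sheaves $I_1$ and $I_2$ on $U$. Suppose that the maps $F\to\Gam_i/\Gam_i^{(\omega)}$ have the same kernel. Then $I_1=I_2$ near every bad point of $U$.
\end{prop}

\begin{proof}
Let $u$ be a bad point of the zero scheme $Z_1$ of $I_1$. We show that $I_2\subset I_1$ at $u$. Then $u$ also lies in the zero scheme of $I_2$, and the proposition follows by symmetry.

Let $S$ be the quotient of $\mathcal O_{Z_1,u}$ by a power of its maximal ideal. It is a finite algebra over $k=k(u)$. Choose a finite place $v$ at which $Q_u$ ramifies, and a finite extension $E/k_v$ over which the fiber at $u$ of the principal bundle has a point. By smoothness the bundle is trivial over $S\otimes_kE$, so $\Gam_1$ acts on the finite-dimensional $E$-vector space $(S\otimes_kE)^3$.

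This action is block upper triangular, and each diagonal block is the $3$-dimensional representation given by $\rho_u$. The diagonal blocks factor through the compact group $P$, so can be taken to be integral. After conjugation by a block scalar matrix, the other blocks of the finitely many generators are integral too. The closure of the image of $\Gam_1$ is therefore profinite. It is an extension of a closed subgroup of $P$ by a unipotent group, so it is prosolvable, and $\Gam_1^{(\omega)}$ acts trivially.

The relators of $\Gam_2$ map into $\Gam_1^{(\omega)}$. Hence $I_2$ maps to zero in every such $S$, and so in $\mathcal O_{Z_1,u}$ by Krull's intersection theorem.
\end{proof}

\subsection{Real places}
We use the real cycle class of Borel and Haefliger \cite[\S5]{BH}. For a smooth quasi-projective variety $Y$ over $\R$, this is a ring homomorphism $\mathrm{CH}^*(Y)\to H^*(Y(\R);\F_2)$. It takes the Chern classes of an algebraic vector bundle to the Stiefel--Whitney classes of its bundle of real points. It takes a real point to the dual class of that point, and a non-real closed point to zero.

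\begin{prop}\label{prop:Recip}
Let $Y$ be a smooth quasi-projective variety of dimension $d$ over $\Q$, with a morphism to $U$ whose image contains no bad point. Suppose that $Y^c$ is compact. Then every polynomial of degree $d$ in the Stiefel--Whitney classes of vector bundles on $Y$ defined over $\Q$ vanishes on $[Y^c]$.
\end{prop}

\begin{proof}
The same polynomial in Chern classes is represented by a zero-cycle $\sum n_y[y]$ on $Y$, defined over $\Q$. Its value on $[Y^c]$ is $\sum n_y\nu_y$ modulo $2$, where $\nu_y$ is the number of real embeddings of $k(y)$ that give a point of $Y^c$. If $u$ is the image of $y$, then $\nu_y$ is the number of real places at which $Q_u\otimes k(y)$ ramifies. This algebra ramifies at no finite place. By Hilbert reciprocity, a quaternion algebra over a number field ramifies at an even number of places \cite[\S2.7]{MR}. So every $\nu_y$ is even.
\end{proof}

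\begin{proof}[Proof of Theorem \ref{thm:Euler}]
If $\Gam$ is perfect, then $\Gam\times\Z$ satisfies $(\star)$ and $R(\Gam\times\Z)=R(\Gam)$. We may therefore assume $(\star)$. We prove by induction on dimension that $\chi(Y^c)$ is even for every reduced scheme $Y$ projective over $Z$. Note that $Y^c$ is a compact semialgebraic set.

If $Y$ is smooth, $\chi(Y^c)$ is congruent to the top Stiefel--Whitney number of $Y^c$, which vanishes by Propositions \ref{prop:NoBad} and \ref{prop:Recip}. In general, take a resolution $\wt Y\to Y$ that is an isomorphism off a closed subset $Y_1$, where $Y_1$ and its preimage $\wt Y_1$ have smaller dimension. Then $\chi(Y^c)=\chi(\wt Y^c)-\chi(\wt Y_1^c)+\chi(Y_1^c)$. Taking $Y=Z_{\mathrm{red}}$ proves the theorem.
\end{proof}

\subsection{A mod $2$ count attached to an ideal}\label{ssec:Eps}
Let $I$ be any non-zero ideal sheaf on $U$ whose zero set in $U^c$ is compact. By Hironaka's theorem \cite{Kollar}, $I$ has a \emph{principalization}. This is a projective birational morphism $\pi:\wt U\to U$ over $\Q$, with $\wt U$ smooth, such that $I\mathcal O_{\wt U}=\mathcal O(-D)$ for a divisor $D=\sum m_iD_i$ with simple normal crossings support.

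Let $\mathcal L$ be the real line bundle on the $n$-manifold $\wt U^c$ given by $\mathcal O(D)$, and let $\sigma$ be its canonical section. Each $D_i^c$ is a closed manifold. Pulling back the Thom class by $\sigma$ gives a class $\delta\in H^1_c(\wt U^c;\F_2)$, which is dual to $\sum m_i[D_i^c]$ and maps to $w_1(\mathcal L)$ in ordinary cohomology. Define
\begin{equation}\label{eq:Eps}
\varepsilon_\pi(I)=\Big\langle w(\pi^*TU)\frac{\delta}{1+\delta},[\wt U^c]\Big\rangle
=\sum_i m_i\Big\langle\frac{w(\pi^*TU)}{w(\mathcal L)},[D_i^c]\Big\rangle\in\F_2 .
\end{equation}
For the unit ideal this is zero.

\begin{cor}\label{cor:Compare}
Let $I_1$ and $I_2$ be two such ideals that agree near every bad point, and let $\pi$ be a principalization of $I_1I_2$. Then $\varepsilon_\pi(I_1)=\varepsilon_\pi(I_2)$.
\end{cor}

\begin{proof}
A factor of an invertible ideal is invertible, so $\pi$ principalizes both ideals. We have
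\[
\frac{\delta_1}{1+\delta_1}-\frac{\delta_2}{1+\delta_2}=\frac{\delta_1-\delta_2}{w(\mathcal L_1)w(\mathcal L_2)}.
\]
Hence $\varepsilon_\pi(I_1)-\varepsilon_\pi(I_2)$ is a sum of values of $w(\pi^*TU)/(w(\mathcal L_1)w(\mathcal L_2))$ on manifolds $D_i^c$, where $D_i$ has different multiplicities for the two ideals. Such a $D_i$ maps into the closed set where $I_1\ne I_2$, which contains no bad point. Each term vanishes by Proposition \ref{prop:Recip}.
\end{proof}

\section{The index bundle}\label{sec:Index}

From now on $X$ is a homology $S^1\times S^3$ with a Riemannian metric. Let $M$ be a finite complex and $V$ an $\SO(3)$ vector bundle on $X\times M$. A family of connections on $V$ gives a family of operators
\[
d_A^*\oplus d_A^+:\Omega^1(X;V)\to\Omega^0(X;V)\oplus\Omega^+(X;V),
\]
with an index $\ind V\in KO(M)$. This section proves the following. The statement about $w_1$ is due to Donaldson \cite{Donaldson}.

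\begin{prop}\label{prop:Index}
If $V$ is trivial on each slice $X\times\{y\}$, then the total Stiefel--Whitney class of $\ind V$ is $1$.
\end{prop}

\subsection{}
We work in complex $K$-theory, and use the same letter for a real bundle and its complexification. The operations $\lambda^2$ and $\psi^2(x)=x^2-2\lambda^2x$ act on $K^{-1}(T)=\wt K(S^1\wedge T_+)$. Products in the reduced $K$-ring of a suspension vanish, so on this group $\lambda^2$ is additive and $\psi^2=-2\lambda^2$. We also use the identity
\begin{equation}\label{eq:Lambda}
\lambda^2(xy)=x^2\lambda^2(y)+\lambda^2(x)\psi^2(y).
\end{equation}
The Bott class $\beta\in\wt K(S^2)$ satisfies $\beta^2=0$, $\lambda^2\beta=-\beta$, and $\psi^2\beta=2\beta$. These facts and Bott periodicity hold equally in equivariant $K$-theory \cite{Segal}.

\begin{lem}\label{lem:K}
Let $T$ be a finite complex, $V$ an $\SO(3)$ bundle on $S^3\times T$, and $V'$ its restriction to $\{pt\}\times T$. There is a class $z\in K^{-1}(T)$ with
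\[
V-V'=4\beta z\ \text{ in } K(S^3\times T),\qquad (V'-1)z=\psi^2z .
\]
\end{lem}

\begin{proof}
Regard $V'$ also as a bundle on $S^3\times T$. Restriction to $T$ is an isomorphism on $H^2$, so $w_2(V)=w_2(V')$. The pair $(V,V')$ therefore lifts to a principal bundle for $\SO(4)=(\SU(2)\times\SU(2))/\pm1$. Its quotient by the first factor is $S^3\times\widehat T$, where $\widehat T\to T$ is the frame bundle of $V'$.

We obtain an $\SU(2)$ vector bundle $W$ on $S^3\times\widehat T$ that is equivariant for the second factor. The central element $-1$ of that factor acts trivially on the base and by $-1$ on $W$. Equivariant $K$-theory splits according to the sign by which $-1$ acts, and the even part is the ordinary $K$-theory of the quotient. Under this identification
\[
\lambda^2W=1,\qquad \psi^2W=V-1 .
\]
The restriction $W'$ of $W$ to $\{pt\}\times\widehat T$ satisfies the same identities with $V'$.

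By Bott periodicity, $W=W'+\beta b$ for an odd class $b\in K^{-1}_{\SU(2)}(\widehat T)$. Put $z=-\lambda^2b$. This class is even, so lies in $K^{-1}(T)$, and $\psi^2b=2z$. Therefore
\[
V-V'=\psi^2(\beta b)=4\beta z .
\]
Next, \eqref{eq:Lambda} gives
\[
0=\lambda^2W-\lambda^2W'=W'\beta b+\lambda^2(\beta b)=\beta(W'b-\psi^2b),
\]
so $W'b=2z$. Apply $\lambda^2$ to this equation. By \eqref{eq:Lambda} the left side becomes $\lambda^2(b)\psi^2(W')=-(V'-1)z$. The right side becomes $2\lambda^2z=-\psi^2z$.
\end{proof}

Let $J\subset K(M)$ be the group of classes of rank zero whose total Chern class is $1$ modulo $2$.

\begin{lem}\label{lem:J}
The group $J$ is an ideal. It contains $\psi^2x$ for every $x$ of rank zero. It also contains $2xy$ for all $x,y\in K^{-1}(M)$, where $xy\in K^{-2}(M)\cong K(M)$ is the graded product.
\end{lem}

\begin{proof}
If $x$ has rank zero and $\ell$ is a line bundle, then $c(x\ell)=\sum_ic_i(x)(1+c_1(\ell))^{-i}$. So $J$ is an ideal by the splitting principle. The second claim follows from $c_i(\psi^2x)=2^ic_i(x)$. Finally, $xy$ is pulled back from $\mathrm U(N)\times\mathrm U(N)$ for some $N$. The mod $2$ cohomology of this space is an exterior algebra, so all classes of positive degree have square zero. Hence $c(2xy)=c(xy)^2\equiv1$.
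\end{proof}

\subsection{Proof of Proposition \ref{prop:Index}}
The manifold $X$ is spin, and its Euler characteristic and signature vanish. So $c_2(S^+)=0$, and the spinor bundle $S^+$ has a unit section. Clifford multiplication on this section identifies $T^*X$ with $S^-$ and $\R\oplus\bigwedge^+$ with $S^+$ as real bundles. It identifies the symbol of $d^*\oplus d^+$, up to constants on the two summands, with that of the Dirac operator. Thus $\ind V$ is the real class underlying the complex index $\iota\in K(M)$ of the family of Dirac operators twisted by $V\otimes\C$. Since $w(\ind V)$ is the reduction of $c(\iota)$, we must show that $\iota\in J$. The hypothesis on slices shows that $\iota$ has rank zero.

Generators of $H^1(X)$ and $H^3(X)$ are represented by maps to $S^1$ and $S^3$, the latter because $S^3$ is the $4$-skeleton of $K(\Z,3)$. By Poincar\'e duality they combine to a homology equivalence $X\to S^1\times S^3$. As $B\SO(3)$ is simply connected, obstruction theory shows that $V$ is pulled back from a bundle on $S^1\times S^3\times M$, which we also call $V$.

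The $K$-theory of $S^1\times S^3\times M$ is free over $K^*(M)$ on the standard classes $1,e_1,e_3,e_1e_3$. By the families index theorem \cite{AS}, the index along $X$ is the $K^*(M)$-linear map taking these to $0,0,0,\pm1$. Put $T=S^1\times M$, and write each $x\in K^*(T)$ as $x_0+e_1x_1$ with $x_0,x_1\in K^*(M)$. Lemma \ref{lem:K} gives
\[
\iota=\pm4z_1,\qquad z_1\in K^{-2}(M)\cong K(M).
\]
In particular $z_1$ has rank zero.

Set $a=V'-1$. Since $\psi^2\beta=2\beta$, the two components of $az=\psi^2z$ are
\[
a_0z_0=-2\lambda^2z_0,\qquad a_0z_1+a_1z_0=2\psi^2z_1 .
\]
Multiplying the second equation by $a_0$ and using the first,
\[
a_0^2z_1=2a_0\psi^2z_1+2a_1\lambda^2z_0 .
\]
Both $a_1$ and $\lambda^2z_0$ lie in $K^{-1}(M)$, so $a_0^2z_1\in J$ by Lemma \ref{lem:J}.

Here $a_0=V_0-1$ for an $\SO(3)$ bundle $V_0$ on $M$. Pullback to the real flag bundle of $V_0$ is injective on mod $2$ cohomology, so we may assume that $V_0=\ell_1+\ell_2+\ell_1\ell_2$ with $\ell_1^2=\ell_2^2=1$. Then $V_0^2=3+2V_0$, so $a_0^2=4$. Therefore $\iota=\pm a_0^2z_1\in J$. \qed

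\section{Flat connections and Theorems \ref{thm:Main}--\ref{thm:Solvable}}\label{sec:Gauge}

We now compare the gauge theoretic count with the number defined in \S\ref{ssec:Eps}.

\begin{thm}\label{thm:Count}
Let $X$ be a strongly admissible homology $S^1\times S^3$. Let $I$ be the ideal sheaf associated in \S\ref{ssec:U} with a presentation of $\pi_1(X)$, and let $\pi$ be any principalization of $I$. Then $2\lfo(X)$ is an integer congruent to $\varepsilon_\pi(I)$ modulo $2$.
\end{thm}

\subsection{The Euler number}
We refer to \cite{DK} for the standard facts of gauge theory used below. Consider $L^2_4$ connections with trivial stabilizer on the trivial $\SO(3)$ bundle over $X$. Their quotient $\mathcal B$ by the group of all $L^2_5$ maps $X\to\SO(3)$ is a Hilbert manifold, and there is a universal $\SO(3)$ bundle on $X\times\mathcal B$. The assignment $\Phi(A)=F_A^+$ is a smooth Fredholm section of index $0$ of a Hilbert bundle $\mathcal E\to\mathcal B$, whose fibers are spaces of $L^2_3$ self-dual forms. Chern--Weil theory gives
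\begin{equation}\label{eq:CW}
\|F_A^-\|_{L^2}=\|F_A^+\|_{L^2},
\end{equation}
so the zeros of $\Phi$ are flat. Every flat $\SO(3)$ bundle on $X$ is trivial as a bundle, since $w_2$ and $p_1$ vanish. By Lemma \ref{lem:Compact}, holonomy identifies the zero set of $\Phi$ with the compact space $R=R(\Gam)$.

The $\SU(2)$ gauge transformations give a subgroup of index $|H^1(X;\Z/2)|=2$. Dividing by this subgroup instead gives a double cover $\widehat{\mathcal B}\to\mathcal B$, in which the preimage of $R$ is the unperturbed space $\mathcal M^*(X)$. For small perturbations the irreducible solutions stay away from the reducible ones and close to this compact set \cite{FO,RS1,Ma}. Thus $4\lfo(X)$ is by definition the Euler number of the pullback of $\Phi$, that is, the signed count of zeros of a small generic perturbation near $\mathcal M^*(X)$.

The signs come from an orientation of the determinant line bundle on $\widehat{\mathcal B}$. This space is connected, because connections with non-trivial stabilizer have infinite codimension. Proposition \ref{prop:Index} with $M=S^1$ shows that the determinant line bundle is already orientable on $\mathcal B$, so the orientation descends. As in \cite[\S4]{RS2}, it follows that
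\begin{equation}\label{eq:Half}
2\lfo(X)=e(\Phi)\in\Z,
\end{equation}
where $e(\Phi)$ is the Euler number of $\Phi$ on $\mathcal B$.

\subsection{Holonomy and curvature}
Represent $x_1,\dots,x_m$ by embedded loops that meet only at the base point. Holonomy along these loops defines a smooth map $h$ from a neighborhood of $R$ in $\mathcal B$ to $U^c$, which identifies $R$ with $Z^c$. It is a submersion, since the holonomies can be varied independently.

The next two lemmas compare $\Phi$ with $f$. Fix a smooth flat connection $A_0$ representing a point of $R$, with holonomy $g^0\in\SO(3)^m$. Constants $C$ may depend on $A_0$.

\begin{lem}\label{lem:Lower}
For $A$ near $A_0$ we have $|f(h(A))|\le C\|F_A^+\|_{L^2_3}$.
\end{lem}

\begin{proof}
Each relator is represented by a loop bounding a fixed singular disk. The distance from the holonomy of this loop to the identity is bounded by the integral of $|F_A|$ over the disk. Hence $|f(h(A))|\le C\|F_A\|_{C^0}\le C\|F_A\|_{L^2_3}$. The operator $d_A$ has injective symbol on anti-self-dual forms, so
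\[
\|F_A^-\|_{L^2_3}\le C\big(\|d_AF_A^-\|_{L^2_2}+\|F_A^-\|_{L^2}\big)
\]
uniformly for $A$ near $A_0$. The Bianchi identity $d_AF_A^-=-d_AF_A^+$ and \eqref{eq:CW} bound the right side by $C\|F_A^+\|_{L^2_3}$.
\end{proof}

\begin{lem}\label{lem:Upper}
For $g\in\SO(3)^m$ near $g^0$ there is a connection $A_g$, depending continuously on $g$, with $A_{g^0}=A_0$ and
\[
\|F_{A_g}\|_{L^2_3}\le C|f([g])|,\qquad \mathrm{dist}\big(h(A_g),[g]\big)\le C|f([g])| .
\]
\end{lem}

\begin{proof}
Put $\eta=|f([g])|$. If two fixed words have the same image in $\Gam$, then their values at $g$ differ by $O(\eta)$.

Cover $X$ by finitely many small convex balls $O_a$, with the base point in $O_0$, and let $\varphi_a$ be a subordinate partition of unity. Parallel transport for $A_0$ along chosen paths from the base point gives parallel frames $\tau_a:O_a\to\SO(3)$. On overlaps $\tau_a=\tau_b\,c_{ba}(g^0)$, where $c_{ba}$ is a word representing the loop determined by the two paths. On a triple overlap, $c_{bd}c_{da}$ and $c_{ba}$ have the same image in $\Gam$.

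Let $\Pi$ be the polar retraction of a neighborhood of $\SO(3)$ in the space of matrices onto $\SO(3)$. It commutes with right multiplication by $\SO(3)$. For $g$ near $g^0$ define frames
\[
\theta_a=\Pi\Big(\sum_b\varphi_b\,\tau_b\,c_{ba}(g)\Big)\quad\text{on }O_a .
\]
Then $\theta_a=\theta_d\,c_{da}(g)+O(\eta)$ on $O_a\cap O_d$, in every $C^r$ norm. Let $\nabla_a$ be the flat connection on $O_a$ for which $\theta_a$ is parallel, and set $A_g=\sum\varphi_a\nabla_a$. For $g=g^0$ we have $\theta_a=\tau_a$ and $A_g=A_0$.

The matrices $c_{da}(g)$ are constant on $X$, so $\nabla_a-\nabla_d=O(\eta)$ on overlaps. Hence $A_g-\nabla_a=O(\eta)$ on $O_a$ in every $C^r$ norm, which gives the curvature bound. It also shows that, in the frame $\theta_0$, the holonomy of $A_g$ along $x_i$ is within $O(\eta)$ of the product of the $c_{da}(g)$ over a chain of balls covering the loop. The corresponding word equals $x_i$ in $\Gam$, so this holonomy is $g_i+O(\eta)$.
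\end{proof}

\subsection{Reduction to finite dimensions}

\begin{prop}\label{prop:Reduce}
There are an open neighborhood $\Omega$ of $R$ in $U^c$, a smooth vector bundle $\mathcal F\to\Omega$ of rank $n$, and a smooth section $s$ of $\mathcal F$ with zero set $R$, such that:
\begin{enumerate}
\item the mod $2$ Euler number of $s$ is $e(\Phi)$ modulo $2$;
\item near each point of $R$ we have $C^{-1}|f|\le|s|\le C|f|$;
\item for any map from a closed manifold to $R$, the pullbacks of $\mathcal F$ and $T\Omega$ have the same Stiefel--Whitney classes.
\end{enumerate}
\end{prop}

\begin{proof}
At a flat connection $A$, Stokes' theorem gives $\|d_A^+a\|_{L^2}=\|d_A^-a\|_{L^2}$. So the kernel of $D\Phi$ at a point of $R$ is $H^1(\Gam;\mathfrak{so}_3)$. On this kernel $dh$ is the pullback to the cohomology of the free group on $x_1,\dots,x_m$, which is injective. The bundle $\mathcal K=\ker dh$ has codimension $n$ and $D\Phi$ has index $0$. Thus along $R$ the map $D\Phi|_{\mathcal K}$ is injective, with closed image of codimension $n$.

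Extend $D\Phi$ off $R$ using a connection on $\mathcal E$. Near $R$ the image $D\Phi(\mathcal K)$ is still a subbundle, and we let $\mathcal F$ be a smooth complement. Let $\bar\Phi$ be the section of $\mathcal E/\mathcal F$ induced by $\Phi$. Along $R$ its derivative is an isomorphism on $\mathcal K$. By the inverse function theorem, $(h,\bar\Phi)$ is a chart on $\mathcal B$ near each point of $R$, once $\mathcal E/\mathcal F$ is locally trivialized.

So $N=\bar\Phi^{-1}(0)$ is an $n$-manifold near $R$, on which $h$ is a local diffeomorphism. Since $h$ is injective on the compact set $R$, we can shrink $N$ so that $h$ identifies it with a neighborhood $\Omega$ of $R$. Let $s=\Phi|_N$, which is a section of $\mathcal F$.

A small generic perturbation of $s$, extended to a neighborhood of $N$ with values in $\mathcal F$, gives a transverse perturbation of $\Phi$ with the same zeros. This proves (1).

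The lower bound in (2) is Lemma \ref{lem:Lower}. In the chart above, the point of $N$ over $h(A)$ is obtained from $A$ by setting the coordinate $\bar\Phi$ to zero. As $\Phi$ is locally Lipschitz,
\[
|s(h(A))|\le C\big(\|\Phi(A)\|+\|\bar\Phi(A)\|\big)\le C\|\Phi(A)\| .
\]
Apply this to the connection $A_g$ of Lemma \ref{lem:Upper}. We get $|s(h(A_g))|\le C|f([g])|$, and then $|s([g])|\le C|f([g])|$ because $s$ is locally Lipschitz. This proves (2).

Along $R$, the bundle $\mathcal F$ surjects onto the cokernel of $D\Phi$, and $TN=(D\Phi)^{-1}\mathcal F$. So $TN-\mathcal F$ is the index of the family $D\Phi$. This equals the index of the family $d_A^*\oplus d_A^+$ for the universal bundle, since $d_A^*$ is onto with kernel $T_A\mathcal B$. Now (3) follows from Proposition \ref{prop:Index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Count}}
Let $\wt\Omega\subset\wt U^c$ be the preimage of $\Omega$. The map $\pi:\wt\Omega\to\Omega$ is proper and is a diffeomorphism over a dense open set, so it has mod $2$ degree one. Hence $s$ and $\pi^*s$ have the same mod $2$ Euler number.

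Near a real point of $D$ there are coordinates $y_1,\dots,y_n$ and a frame of $\mathcal L$ in which $\sigma$ is a monomial $y_1^{m_1}\cdots y_r^{m_r}$. This monomial generates the ideal of $\pi^*f$, so Proposition \ref{prop:Reduce}(2) gives
\[
C^{-1}|\sigma|\le|\pi^*s|\le C|\sigma| .
\]
A smooth function that vanishes on $\{y_i=0\}$ is smoothly divisible by $y_i$. Applying this repeatedly, the upper bound shows that $\pi^*s=s'(\sigma)$ for a smooth bundle map $s':\mathcal L\to\pi^*\mathcal F$. This map is unique, so it is defined on all of $\wt\Omega$, and the lower bound shows that it vanishes nowhere.

Thus $\pi^*\mathcal F\cong\mathcal L\oplus\mathcal F'$, with $\pi^*s$ corresponding to $(\sigma,0)$. By multiplicativity of Thom classes, the mod $2$ Euler number of $\pi^*s$ is
\[
\big\langle\delta\cdot w_{n-1}(\mathcal F'),[\wt\Omega]\big\rangle=\sum_im_i\Big\langle\frac{w(\pi^*\mathcal F)}{w(\mathcal L)},[D_i^c]\Big\rangle .
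\]
Each $D_i^c$ is a closed manifold mapping to $R$. Proposition \ref{prop:Reduce}(3) lets us replace $\mathcal F$ by $TU$, and the sum becomes \eqref{eq:Eps}. Proposition \ref{prop:Reduce}(1) and \eqref{eq:Half} finish the proof. \qed

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:Main} and \ref{thm:Star}]
For a $\Z[\Z]$-homology $S^1\times S^3$ we have $H=0$, since $H$ is the first homology of the infinite cyclic cover. So it suffices to assume $(\star)$. Then $X$ is strongly admissible by Lemma \ref{lem:StarAdm}. By Proposition \ref{prop:NoBad}, $I$ agrees with the unit ideal near every bad point, so $\varepsilon_\pi(I)=0$ by Corollary \ref{cor:Compare}. Theorem \ref{thm:Count} shows that $2\lfo(X)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Solvable}]
Let $X_1$ and $X_2$ be strongly admissible with fundamental groups $\Gam_1$ and $\Gam_2$, and identify $\Gam_1/\Gam_1^{(\omega)}$ with $\Gam_2/\Gam_2^{(\omega)}$. The fiber product of $\Gam_1$ and $\Gam_2$ over this group surjects onto both factors, so it contains a finite set whose projections generate both. This set gives presentations as in Proposition \ref{prop:NearBad}. Corollary \ref{cor:Compare} and Theorem \ref{thm:Count} then give $2\lfo(X_1)\equiv2\lfo(X_2)$ modulo $2$.
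\end{proof}

\section{Examples}\label{sec:Examples}

We close by testing the hypotheses against known calculations. For a knot $K\subset S^3$, let $X_r(K)$ be the mapping torus of the covering transformation of the $r$-fold cyclic branched cover of $K$. Its Alexander module is the first homology of that cover. When this module is finite,
\begin{equation}\label{eq:Sig}
\lfo(X_r(K))=\frac18\sum_{j=1}^{r-1}\mathrm{sign}^{j/r}(K),
\end{equation}
where the terms are Levine--Tristram signatures \cite{LRS2,Ma}.

\subsection{Twist knots}
Let $K$ be a twist knot with Alexander polynomial $at^2-(2a-1)t+a$, where $a\neq0$, and take $r=3$. With $\omega$ a primitive cube root of unity, $H=\Z[\omega]/(3a-1)$, so $X_3(K)$ is strongly admissible. Condition $(\star)$ holds exactly when $3a-1$ has no prime factor congruent to $2$ modulo $3$. By \eqref{eq:Sig}, $\lfo(X_3(K))$ is $\pm\frac12$ for $a>0$ and $0$ for $a<0$.

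For $a>0$ such a prime factor always exists, as Theorem \ref{thm:Star} requires. For $a=-2$, condition $(\star)$ holds although $H\neq0$. For $a=-1$ it fails although $\lfo=0$, so $(\star)$ is not necessary for integrality.

The trefoil, $a=1$, shows where the half comes from. Here $\Gam$ is the semidirect product of the quaternion group of order $8$ with $\Z$, and $R(\Gam)$ is a single point, with tetrahedral image. Its algebra is the Hamilton quaternion algebra over $\Q$. The one ramified real place is balanced by ramification at $2$, which is permitted by the self-conjugate ideal $(2,t^2+t+1)$. By Theorem \ref{thm:Solvable}, every homology $S^1\times S^3$ with this group as $\Gam/\Gam^{(\omega)}$ has $\lfo\in\frac12+\Z$.

\subsection{Dihedral quotients}
Take $r=2$, and let $K$ be the figure-eight knot or the $(2,5)$ torus knot. Both branched covers are lens spaces of order $5$. So both manifolds $X_2(K)$ are admissible, with fundamental group $\Z/5\rtimes\Z$, where $t$ acts by $-1$. Formula \eqref{eq:Sig} gives $\lfo=0$ for the first and $\lfo=\pm\frac12$ for the second. Thus Theorem \ref{thm:Solvable} fails without the condition $(t+1)H=H$.

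\end{document}
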